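\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\epf}{\hfill $\square$\medskip}

\begin{document}
\title{The first Dirichlet eigenvalue of a perforated surface and the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the placement of $N$ discs of equal radius on a flat torus, or on a closed hyperbolic
surface, so as to maximize the first Dirichlet eigenvalue of their complement. For every $N$, and
every radius below the threshold at which the discs can cover the surface, the eigenvalue is shown
to be at most its value for the regular triangular arrangement, with equality for that arrangement
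only. The discs may overlap. It follows that the triangular lattice is optimal among all planar
configurations of a given density, and is asymptotically optimal in bounded domains. The proof
reassembles the eigenfunction of the regular arrangement on the Voronoi cells of an arbitrary one,
and estimates the result by means of an Airy stress function. No computer assistance is required.
\end{abstract}

\section{Introduction}
A surface from which $N$ discs of radius $\varrho$ have been removed is the standard model for
diffusion among absorbing traps. A Brownian particle survives for a long time $t$ with a probability
decaying like $e^{-\lambda t}$, where $\lambda$ is the lowest eigenvalue of the Laplacian with Dirichlet
conditions on the discs. The same quantity is the rate of cooling in the crushed ice problem
\cite{Ka74,RT75}, and it fixes the fundamental tone of a membrane clamped along $N$ circles.
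A basic question is where the traps should be put to make $\lambda$ as large as possible.

For one circular trap in a disc the answer is the centre \cite{He63}, and reflection arguments
restrict the best position of a single trap in other domains \cite{HKK01}. For many traps the question
has been studied in the limit $\varrho \to 0$. The positions then first enter at order
$(\log \varrho)^{-2}$, through the Coulomb energy of $N$ point charges in a uniform neutralizing
background \cite{KTW05}. Thus small traps should form a ground state of the two-dimensional
one-component plasma, and among lattices of small traps the triangular one is best \cite{PIW22}.
The same pattern is expected in the related problem of minimizing the compliance \cite{BSV06}.

The planar problem for point charges has recently been solved. The conjecture of Sandier and Serfaty
\cite{SS12}, that the triangular lattice minimizes the Coulomb energy among all configurations, is proved in
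\cite{Op26a} by a comparison on Voronoi cells, and in \cite{Op26b} as a consequence of universal optimality.
The case of equality on tori is treated in \cite{Ri26}, and the $1/r$ interaction in \cite{MS26}.
These results rest on computer-assisted estimates, and they bear on $\lambda$ only as $\varrho \to 0$.
For traps of fixed size $\lambda$ is not given by a pair interaction, and to our knowledge the
optimality of the triangular lattice has remained open.

Our purpose is to prove it for traps of every size. The argument works equally in constant
negative curvature, where the role of the triangular lattice is taken by the tessellation with
$m \ge 7$ equilateral triangles at each vertex. The result, Proposition \ref{main} below, is that on a
closed flat or hyperbolic surface of Euler characteristic $\chi$,
\begin{equation}\label{1.1}
\lambda \le \Lambda .
\end{equation}
Here $\Lambda$ is the eigenvalue for a single reflecting triangle with angles $\pi/m$, $\pi/2$, $\pi/3$
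and a trap at the first vertex, where $m = 6 - 6\chi/N$. Equality holds precisely for the regular arrangements.

The scheme of bounding a contribution for each piece of a Voronoi cell, and then summing by Euler's formula,
goes back to L.~Fejes T\'oth \cite{FT64}. It is combined with trial potentials in \cite{Op26a,MS26};
see also the transplantation along rays in \cite{Sq26}. The idea of cutting a symmetric solution into sectors
and moving these rigidly is Dubinin's dissymmetrization \cite{Du14}. What we add is a way of fitting such
sectors to an arbitrary Voronoi tessellation, and an estimate of the resulting Dirichlet integral that
needs only monotonicity properties of the eigenfunction.

These monotonicity properties are established in Section 2. In Section 3 the stress function of the
eigenfunction is introduced and bounded, and in Section 4 it is used to estimate trial functions on a single triangle.
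The triangles are assembled in Section 5, where we prove (\ref{1.1}) and deduce its
consequences for the plane and for bounded domains.

\section{The perforated surface}
Let $S$ be a closed connected surface of constant curvature $K \in \{0,-1\}$, with area $|S|$ and
Euler characteristic $\chi$. Given distinct points $p_1,\dots,p_N \in S$, the traps are the sets
${\rm dist}(\cdot,p_j) \le \varrho$. They need be neither disjoint nor embedded. We define
\begin{equation}\label{lam}
\lambda(p_1,\dots,p_N) := \inf \int_S |\nabla \phi|^2 \Big / \int_S \phi^2 ,
\end{equation}
where the infimum is over nonzero $\phi \in H^1(S)$ vanishing on the traps.

Set $m := 6 - 6\chi/N \ge 6$, which need not be an integer, and $\alpha := \pi/m$. Let $\Delta$ be the
geodesic triangle $OFV$ of curvature $K$ with angles $\alpha$, $\pi/2$, $\pi/3$ at $O$, $F$, $V$ respectively,
and with area
$$
|\Delta| = \frac{|S|}{2mN}.
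$$
For $K = 0$ this condition fixes the scale, while for $K=-1$ it follows from the Gauss--Bonnet formula.
Write $h_0 = |OF|$, $L = |FV|$, $R = |OV|$, and suppose throughout that $0 < \varrho < R$.
We denote by $\Lambda$ the lowest eigenvalue of $-\nabla^2$ on the part $\Delta'$ of $\Delta$ at distance
greater than $\varrho$ from $O$, with the Dirichlet condition on the circular arc and the Neumann condition on the
rest of the boundary. The positive eigenfunction, extended by zero to all of $\Delta$, is denoted $\psi$.

By reflection in the sides, $\psi$ is smooth on the closure of $\Delta'$ except possibly at the tip
where, if $\varrho \ge h_0$, the arc meets $FV$. The reflected domain there has a corner of opening less than $\pi/3$,
or a cusp. A sector barrier shows that $\psi$ is at most of the order of the cube of the distance to the tip,
and the boundary gradient estimate then gives $\nabla \psi \to 0$. Thus $\nabla \psi$ is continuous on
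$\overline{\Delta'}$. It vanishes at $F$ and $V$, and by the threefold symmetry the Hessian of $\psi$ at $V$
is $-\Lambda \psi(V)/2$ times the metric $g$.

To treat both curvatures together, let $(\sn r, \cs r)$ stand for $(r,1)$ if $K=0$ and for $(\sinh r, \cosh r)$ if
$K=-1$. Put $\tn = \sn/\cs$ and $C(r) = \int_0^r \sn t \, dt$, so that $\cs = 1 - KC$ and $C(r) = \sn r \tn (r/2)$.
Consider a right triangle with hypotenuse $r$, an angle $\theta$ between the hypotenuse and the leg $h$, and
an angle $\pi/2 - \beta$ between the hypotenuse and the leg $\ell$. Standard trigonometry gives
\begin{equation}\label{trig}
\cs r = \cs h \cs \ell, \qquad \sn h = \sn r \cos \beta, \qquad
\tan \beta = \frac{\sn \ell}{\tn h} = \cs r \tan \theta ,
\end{equation}
and consequently
\begin{align}
& d\beta = \cs r \, d\theta, \quad \sn r \, d\theta = \cos \beta \, d\ell, \quad dr = \sin \beta \, d\ell
&& (h \mbox{ fixed}), \label{dh} \\
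& \cs h \, d\theta = \cs \ell \, d\beta && (r \mbox{ fixed}). \label{dr}
\end{align}

Three coordinate systems will be used on $\Delta$. These are polar coordinates $(r,\theta)$ about $O$,
with $\theta = 0$ on $OF$; polar coordinates $(\rho,\gamma)$ about $V$, with $\gamma = 0$ on $FV$; and
coordinates $(u,s)$, where $s$ is the distance to $OF$ and $u$ is the distance from $O$ to the projection on $OF$.
In the last system the area element is $\cs s \, du \, ds$. A point $x \in \Delta$ and its projection form a
right triangle with $O$, and the corresponding angle $\beta$ is written $\beta_x$. By (\ref{trig}),
$0 \le \beta_x \le \pi/6$. The point $(h_0,s)$ of $FV$ is written $e(s)$, and $\beta(s) := \beta_{e(s)}$.
With $T := \tn h_0$ we have
\begin{equation}\label{T}
\sn s = T \tan \beta(s), \qquad \sn L = T/\sqrt{3}, \qquad \cs L \le 2/\sqrt{3}.
\end{equation}

\begin{proposition}\label{mono}
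The function $\psi(e(s))$ is nondecreasing, and in $\Delta'$ we have
$\psi_u \ge 0$, $\psi_\theta \ge 0$ and $\psi_\gamma \le 0$.
\end{proposition}

\pf
We begin with a form of the maximum principle. Let $n \ge 0$ be continuous on $\overline{\Delta'}$ and
vanish on the arc and at the corners. Suppose that where it is positive, $n$ is a locally Lipschitz weak
subsolution of $-\nabla^2 n = \Lambda n$ with the Neumann condition. Testing against $(n - \epsilon)_+$ and letting
$\epsilon \to 0$ gives $\int |\nabla n|^2 \le \Lambda \int n^2$. Hence $n$ is a multiple of $\psi$, and $n(V)=0$
forces $n = 0$.

Let $X_1,X_2,X_3$ be the Killing fields of unit speed translation along the oriented sides $OF$, $FV$, $OV$.
Each $X_i \psi$ satisfies the eigenvalue equation, together with the Neumann condition on side $i$.
The tangential component of a Killing field is constant along any geodesic. This shows, first,
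that each $X_i$ has a nonnegative component along the rays from $O$, so that $X_i \psi \ge 0$ on the arc.
Second, since $\nabla \psi$ is tangent to the sides, it shows that on side $j \ne i$
$$
X_i \psi = g_{ij} X_j \psi, \qquad g_{12} = 0, \quad g_{13} = \cos \alpha, \quad g_{23} = \tfrac12 ,
$$
where $g_{ji} = g_{ij}$. Now take $n = \max (0, -X_1\psi, -X_2\psi, -X_3\psi)$, which is a subsolution in the interior.
As $0 \le g_{ij} < 1$, near a point of side $j$ at which $n > 0$ we have $n = -X_j \psi$, and so the Neumann
condition holds there. Therefore $n = 0$. This gives the first two assertions, because $X_1 = \partial_u$.

The fields $\partial_\theta$ and $\partial_\gamma$ are also Killing fields. The function $\psi_\theta$ vanishes on
$OF$, $OV$ and the arc, and is nonnegative on $FV$. The function $\psi_\gamma$ vanishes on $FV$ and $OV$. It
is nonpositive on $OF$ and on the arc, since there $\nabla \psi$ points away from $O$, and $\gamma$ decreases
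along rays from $O$. Applying the maximum principle to $(-\psi_\theta)_+$ and $(\psi_\gamma)_+$ completes the proof.
\epf

The integrand of the quadratic form associated with (\ref{lam}) will be shifted by a constant. Thus we put
\begin{equation}\label{W}
U := b - \Lambda \psi^2, \qquad W := |\nabla \psi|^2 + U, \qquad
\int_0^L W(e(s)) \cs s \, ds = 0,
\end{equation}
the last condition being the definition of $b$. Functions on $FV$ will be regarded as functions of either $s$ or
$\rho = L - s$, and a prime on such a function means $d/d\rho$. On this side $U' \ge 0$, and $W = U + P$ with
$P := (\psi')^2$. The next result bounds $P$ in terms of $U'$.

\begin{proposition}\label{edge}
Let $f \ge 0$ be bounded on $(0,L]$, with $f(\rho)/\sn \rho$ nonincreasing. Then
\begin{equation}\label{PU}
\int_0^L f P \, d\rho \le \int_0^L f \tn (\rho/2) \, U' \, d\rho .
\end{equation}
\end{proposition}

\pf
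Put $w = -\psi' \ge 0$. Since $\psi_\gamma \le 0$, with equality on $FV$, we have $\psi_{\gamma \gamma} \le 0$ on $FV$.
The eigenvalue equation then gives $(w \sn \rho)' \le \Lambda \psi \sn \rho$ outside the trap, and so
$$
w(\rho) \sn \rho \le \Lambda \Big ( C(\rho) \psi(\rho) + \int_0^\rho C(t) w(t) \, dt \Big ).
$$
This holds trivially inside the trap. Multiply by $fw/\sn \rho$ and integrate. In the double integral use
$\int_t^L (f w/\sn \rho) \, d\rho \le f(t) \psi(t)/\sn t$. The outcome is
$\int f P \le 2 \Lambda \int f \tn (\rho/2) \psi w$, which is (\ref{PU}).
\epf

\section{The stress function}
To compare integrals of $W$ over different triangles we use the conservation laws of the eigenvalue equation.
These are conveniently expressed through an analogue of the Airy function of plane elasticity.
Define a symmetric tensor on $\Delta \backslash \{O\}$ by
\begin{equation}\label{Sig}
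\Sigma := \left \{ \begin{array}{ll}
2 \, d\psi \otimes d\psi + (U - |\nabla \psi|^2) g, & r > \varrho, \\
b g - j(\theta) \sn r \, d\theta \otimes d\theta, & r < \varrho.
\end{array} \right.
\end{equation}
Here $j(\theta) = |\nabla \psi(\varrho+,\theta)|^2 \sn \varrho$ if the point $(\varrho,\theta)$ belongs to $\Delta$, and
$j(\theta) = 0$ otherwise. For every unit vector $\mathbf t$,
\begin{equation}\label{SW}
\Sigma(\mathbf t,\mathbf t) \le W.
\end{equation}
If $\mathbf t$ is tangent to a side of $\Delta$ and $\mathbf n$ is the normal, then
$\Sigma(\mathbf t,\mathbf t) = W$ and $\Sigma(\mathbf t,\mathbf n) = 0$ along that side.

\begin{proposition}\label{airy}
There is a $C^1$ function $A$ on $\Delta \backslash \{O\}$, which is $C^2$ on either side of the arc, such that
\begin{equation}\label{A}
{\rm Hess} \, A + K A g = - \Sigma, \qquad A(V) = 0, \qquad \nabla A(V) = 0.
\end{equation}
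Its normal derivative vanishes on all three sides of $\Delta$.
\end{proposition}

\pf
On a simply connected surface of constant curvature, the integrability condition of the linear system (\ref{A})
for $(A,\nabla A)$ is the Codazzi equation for $\Sigma$ \cite{Fe81}. In two dimensions this says that
$\Sigma - ({\rm tr} \, \Sigma) g$ has zero divergence. For $r > \varrho$ the latter tensor is
$2 \, d\psi \otimes d\psi - W g$, with divergence $2(\nabla^2 \psi + \Lambda \psi) d\psi = 0$. For $r < \varrho$
the term $bg$ is parallel, while $j \sn r \, d\theta \otimes d\theta$ is the result of applying ${\rm Hess} + Kg$ to
$k(\theta) \sn r$, where $k_{\theta\theta} + k = j$. The choice of $j$ makes $\Sigma(\partial_\theta, \cdot)$ continuous across the
arc. The solutions on its two sides therefore satisfy the same ordinary differential equations along it, and they
join to give a $C^1$ function.

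Because $\Sigma(\mathbf t, \mathbf n) = 0$, the normal derivative of $A$ is constant on each side. It thus
vanishes on $OV$ and $FV$. On $FV$ we have $(A_s \cs s + K A \sn s)_s = - W \cs s$, so (\ref{W}) implies
$A_s(F) = 0$. This is the normal derivative on $OF$.
\epf

We write
$$
a(s) := A(e(s)), \qquad y := a' = - \frac{da}{ds}, \qquad A_0 := A(F), \qquad \omega := W(F) + K A_0 .
$$
Then $y' + Ka = -U - P$, and $y$ vanishes at both ends of $FV$. All the estimates below are in terms of the two
numbers $A_0$ and $\omega$, whose values will not be needed.

\begin{proposition}\label{side}
We have $\omega > 0$. The function $y$ is positive in the interior of $FV$, and $y/\sn \rho$ is decreasing in $\rho$.
Furthermore, for $0 \le s \le L$,
\begin{align}
& a(s) \le \frac{\omega T^2}{2} \Big ( \frac13 - \tan^2 \beta(s) \Big ), \label{ab} \\
& \int_0^s U(e(t)) \cs t \, dt \ge - \frac{2}{\sqrt{3}} \, \omega \sn s . \label{Ub}
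\end{align}
In particular $0 < A_0 \le \omega T^2/6$.
\end{proposition}

\pf
Let $Q = y \cs \rho - y' \sn \rho = - \sn^2 \rho \, (y/\sn \rho)'$. From the equation $(y'+P)' + Ky = -U'$ we obtain
$$
Q(\rho) = P(\rho) \sn \rho + \int_0^\rho ( U' \sn t - P \cs t ) \, dt \ge \int_0^\rho \tn (t/2) \, U' \, dt > 0 .
$$
The first inequality is (\ref{PU}), with $f = \cs$ on $(0,\rho]$ and $f=0$ beyond, combined with the identity
$\sn t - \cs t \tn (t/2) = \tn (t/2)$. The second holds because $\psi''(0) < 0$. As $y$ vanishes at $\rho = L$, and
$Q(L) = \omega \sn L$, the initial assertions follow. Taking $f = 1$ in (\ref{PU}) now shows
$\int_0^L P \le \omega \sn L$. Hence by (\ref{W}) and (\ref{T}) the inequality (\ref{Ub}) holds for $s = L$.
It then holds for all $s$, since $U(e(s))$ is nonincreasing.

Solving the same differential equation from $\rho = L$, where $y = P = 0$ and $y' = -\omega$, gives
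$$
y(\rho) = \omega \sn (L - \rho) - \int_\rho^L \Big ( U'(t) \sn (t - \rho) - P(t) \cs (t - \rho) \Big ) dt .
$$
Integrate over $0 \le \rho \le L - s$. With $\bar{t} := (t - L + s)_+$ and $f(t) := \sn t - \sn \bar{t}$, the result is
$$
a(s) = \omega \int_s^L \sn t \, dt - \int_0^L f(t) \Big ( U'(t) \tn \frac{t + \bar{t}}{2} - P(t) \Big ) dt .
$$
The ratio $f(t)/\sn t$ is nonincreasing, so the last integral is nonnegative by (\ref{PU}). Thus
$a(s) \le \omega (\sn^2 L - \sn^2 s)/2$, which according to (\ref{T}) is (\ref{ab}).
\epf

We also require bounds away from the side $FV$.

\begin{proposition}\label{inner}
On $OF$ we have $W \ge W(F)$ and $A_r \ge \omega (h_0 - r)$. Throughout $\Delta \backslash \{O\}$,
\begin{equation}\label{Ab}
A \le A_0 - \frac{\omega}{2} (h_0 - r)_+^2 .
\end{equation}
\end{proposition}

\pf
On $OF$, Proposition \ref{mono} gives $W \ge U \ge U(F) = W(F)$. As a function of $\delta = h_0 - r$, the difference
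$E = A_0 - A$ therefore satisfies $E_{\delta \delta} + KE \ge \omega$ there, with zero initial data.
Hence $E_\delta \ge \omega \delta$ and $E \ge \omega \delta^2/2$. This proves (\ref{Ab}) on $OF$, and it holds on $FV$
because $y \ge 0$. It remains to show that $A_\theta \le 0$.

The trace of (\ref{A}) shows that $(\nabla^2 + 2K) A_\theta = 4 \Lambda \psi \psi_\theta \ge 0$ in $\Delta'$.
So $A_\theta$ is subharmonic in $\Delta'$ wherever it is positive. It vanishes on $OF$ and $OV$, and is nonpositive on $FV$.
On the arc and inside the trap $\Sigma(\partial_r,\partial_\theta) = 0$, which by (\ref{A}) means
$(A_\theta/\sn r)_r = 0$. This excludes a positive maximum on the arc, and so $A_\theta \le 0$ in $\Delta'$.
The same relation carries the sign along rays into the trap.
\epf

Consider now $H := A \cs r - A_r \sn r$. It follows from (\ref{A}) that
$dH = \sn r \, \Sigma(\partial_r, \cdot)$. Near $O$ the function $H$ is thus radial, and it has a finite limit $H_0$ at $O$.
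Integrating along rays gives
\begin{equation}\label{Gam}
\Gamma(r,\theta) := H_0 + \int_0^r W(t,\theta) \sn t \, dt = H(r,\theta) + 2 \int_0^r \frac{\psi_\theta^2}{\sn t} \, dt .
\end{equation}
In particular $\Gamma \ge H$, with equality on $OF$ and $OV$, and $\Gamma(V) = 0$.

Let a geodesic triangle have a distinguished vertex, its apex, with angle $\Theta$. For a Lipschitz function $\phi$ on
the triangle we define the \emph{cost} to be
\begin{equation}\label{cost}
H_0 \Theta + \int \big ( |\nabla \phi|^2 - \Lambda \phi^2 + b \big ).
\end{equation}
This is additive when the triangle is divided by rays from the apex. Let $G(s)$ be the cost of $\psi$ on
the triangle $OFe(s)$ with apex $O$. It is the integral of $\Gamma \, d\theta$ along $FV$ from $F$ to $e(s)$.
Since $\int_\Delta (|\nabla \psi|^2 - \Lambda \psi^2) = 0$, the cost of $\psi$ on all of $\Delta$ is
\begin{equation}\label{c}
c := G(L) = H_0 \alpha + b |\Delta| .
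\end{equation}

\begin{proposition}\label{Gp}
The function $G$ is strictly increasing, and
\begin{equation}\label{Gb}
G(s) \ge \beta(s) a(s), \qquad c - G(s) \ge 0.58 \Big ( \frac{\pi}{6} - \beta(s) \Big ) a(s).
\end{equation}
The first inequality is strict for $s > 0$. In particular $c > 0.3 A_0$.
\end{proposition}

\pf
On $FV$ we have $A_r = - y \sin \beta$. By (\ref{dh}),
$$
\Gamma \, d\theta \ge H \, d\theta = a \, d\beta + y \sin \beta \cos \beta \, ds .
$$
As $a$ is positive and decreasing for $s < L$, this gives the monotonicity and the first inequality.
For the second, integrate by parts and use $\sin \beta \cos \beta \ge 0.82 \beta$ on $[0,\pi/6]$ to get
$$
c - G(s) \ge 1.82 \int_s^L (\beta(t) - \beta(s)) \, y \, dt .
$$
By (\ref{T}), $d\beta/dt = T \cs t/(T^2 + \sn^2 t)$. This is decreasing (note that $T<1$ if $K=-1$), so $\beta$ is concave.
With $\rho = L - t$ and $\rho_0 = L - s$ we thus have $\beta(t) - \beta(s) \ge (1 - \rho/\rho_0)(\pi/6 - \beta(s))$.
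The measure $y \, d\rho$ on $[0,\rho_0]$ has mass $a(s)$. Because $y/\sn \rho$ decreases, the mean of
$1 - \rho/\rho_0$ in this measure is at least its mean with respect to $\sn \rho \, d\rho$, and hence at least
$\rho_0^2/(6 C(\rho_0))$. It follows from (\ref{T}) that $C(\rho_0) \le 0.52 \rho_0^2$. So the mean exceeds $0.32$,
and $1.82 \times 0.32 > 0.58$.
\epf

\section{Trial functions on a triangle}
In the application the apex will be the centre of a trap, and the base will be an edge of its Voronoi cell.
For the regular arrangement such a triangle consists of two copies of $\Delta$, and has cost $2c$.
In general the construction depends on whether the line containing the base is at a distance less than $h_0$ from the apex.

\subsection{Bases near the apex}
Adjoin to $\Delta$ the circular sector $-\pi/2 \le \theta \le 0$, $r \le h_0$, and set $\psi(r,\theta) = \psi(r,0)$ there.
Since $\psi_\theta = 0$ on $OF$, the functions $W$ and $\Gamma$ extend in the same way.
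Take $x \in \Delta \backslash \{O\}$ and $\beta_x \le \beta < \pi/2$. Draw the geodesic from $x$ which makes the angle
$\pi/2 - \beta$ with $xO$ on the side of decreasing $\theta$, and end it at its point $z$ closest to $O$.
It crosses $OF$, and after the crossing lies in the sector. We denote by ${\cal V}(x,\beta)$ the cost of
$\psi$ on the right triangle $Oxz$ with apex $O$.

\begin{proposition}\label{der}
Let $x$ have coordinates $(u,s)$, and put $J := \int_u^{h_0} \tn t \, dt$. We have
\begin{align}
\partial_\beta {\cal V}(x,\beta) & \le A(x) - \omega (h_0 - u) \tn u
- \omega \tn^2 u \Big ( 1 - \frac{\cos^2 \beta}{\cos^2 \beta_x} \Big ) \label{D1} \\
& \le A_0 - 0.83 \, \omega J - \omega \tn^2 u \, \sin^2 (\beta - \beta_x) =: D(\beta). \label{D2}
\end{align}
\end{proposition}

\pf
Write $h = |Oz|$ and $\ell = |xz|$, and let $\sigma$ be arc length from $x$. As $\beta$ increases, the side $xz$
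turns inwards about $x$ and the side $Oz$ turns outwards about $O$. By (\ref{dr}) and (\ref{Gam}),
\begin{equation}\label{dV}
\partial_\beta {\cal V} = - \int_0^\ell W \sn \sigma \, d\sigma + \frac{\cs \ell}{\cs h} H(h,0).
\end{equation}
Let $B(t)$ be the value of $A$ at the point of $OF$ with $r = t$. From $W \ge W(F)$ on $OF$ we get
\begin{equation}\label{Hh}
H(h,0) \le B(u) \cs u - B_t(u) \sn u - W(F) (C(u) - C(h)).
\end{equation}

Suppose that $xz$ crosses $OF$ at $\sigma = \sigma_1$, $r = r_1$, so that $h \le r_1 \le u$. Before the crossing,
(\ref{A}) and (\ref{SW}) give $(A \cs \sigma - A_\sigma \sn \sigma)_\sigma \le W \sn \sigma$. At the crossing
$\nabla A$ is tangent to $OF$, and by (\ref{trig}) the value of $A \cs \sigma - A_\sigma \sn \sigma$ is $Z(r_1)$, where
$$
Z(t) := \cs s \, \big ( B(t) \cs (u - t) + B_t(t) \sn (u - t) \big ).
$$
Now $Z_t = - W(t,0) \cs s \sn (u - t)$, and therefore
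$Z(r_1) \ge B(u) \cs s + W(F) (C(\sigma_1) - C(s))$. After the crossing we have $W \ge W(F)$. Altogether
\begin{equation}\label{Wl}
\int_0^\ell W \sn \sigma \, d\sigma \ge B(u) \cs s - A(x) + W(F) (C(\ell) - C(s)).
\end{equation}
Substitute (\ref{Hh}) and (\ref{Wl}) in (\ref{dV}). To simplify, use $\cs \ell \cs h = \cs s \cs u$ if $K=-1$, and
$\ell^2 + h^2 = s^2 + u^2$ if $K = 0$. In both cases we find
$$
\partial_\beta {\cal V} \le A(x) - \frac{\cs s}{\cs^2 h}
\Big ( (W(F) + K B(u)) (\sn^2 u - \sn^2 h) + B_t(u) \sn u \cs u \Big ).
$$
By Proposition \ref{inner}, $W(F) + KB(u) \ge \omega$ and $B_t(u) \ge \omega (h_0 - u)$. Also $\cs s \ge 1$,
$\cs h \le \cs u$ and $\sn h/\sn u = \cos \beta/\cos \beta_x$. This establishes (\ref{D1}).

For (\ref{D2}), note first that $\cos \beta \le \cos \beta_x \cos (\beta - \beta_x)$. Next, with $r = |Ox|$ we have
$\sn r \le (2/\sqrt{3}) \sn u$, whence
$$
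r - u \le \tn r \, \log \frac{\sn r}{\sn u} \le \frac{2}{\sqrt{3}} \Big ( \log \frac{2}{\sqrt{3}} \Big ) \tn u \le 0.17 \tn u .
$$
With $\delta = h_0 - u$ it follows that
$$
\delta \tn u + \tfrac12 (h_0 - r)_+^2 \ge \delta \tn u + \tfrac12 \delta^2 - (r-u) \delta
\ge 0.83 ( \delta \tn u + \tfrac12 \delta^2 ) \ge 0.83 J .
$$
Together with (\ref{Ab}) this gives (\ref{D2}).
\epf

Two consequences will be needed, corresponding to two types of Voronoi vertex. In deriving them we use the
elementary bound
\begin{equation}\label{TJ}
T^2 \le \tn^2 u + 2J .
\end{equation}

\begin{proposition}\label{one}
If $x$ lies on $OF$ or $FV$, then ${\cal V}(x,\beta) \le c$. The inequality is strict unless $x = V$ and $\beta = \pi/6$.
\end{proposition}

\pf
For $x = V$ this is immediate from (\ref{D1}). Let $x = e(s)$ with $s < L$, so that ${\cal V}(x,\beta_x) = G(s)$.
Put $\eta = \pi/6 - \beta_x$ and $\beta = \beta_x + \xi \eta$. For $0 \le \xi \le 1$ the concavity of the sine gives
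$$
1 - \frac{\cos^2 \beta}{\cos^2 \beta_x} = \frac{\sin (\xi \eta) \sin (2 \beta_x + \xi \eta)}{\cos^2 \beta_x}
\ge \xi^2 \Big ( 1 - \frac{3}{4 \cos^2 \beta_x} \Big ) = \frac{3 \xi^2}{4} \Big ( \frac13 - \tan^2 \beta_x \Big ),
$$
and the LHS continues to increase for $\xi > 1$. By (\ref{D1}) and (\ref{ab}),
\begin{equation}\label{xi}
\partial_\beta {\cal V} \le a(s) \big ( 1 - \tfrac32 \min (\xi^2,1) \big ).
\end{equation}
The positive part of the RHS has integral $(2/3)^{3/2} \eta \, a(s) < 0.55 \, \eta \, a(s)$ with respect to $\beta$.
The second inequality in (\ref{Gb}) now shows that ${\cal V} < c$.

If $x$ lies on $OF$, then $\beta_x = 0$ and ${\cal V}(x,0) = 0$. From (\ref{D2}) and (\ref{TJ}),
$\partial_\beta {\cal V} \le A_0 - \omega T^2 \min (\sin^2 \beta, 1/4)$. Thus (\ref{xi}) holds with $s = 0$,
and the conclusion is the same.
\epf

\begin{proposition}\label{three}
Let $x \in \Delta \backslash \{O\}$. Suppose that $\beta_x \le \beta_0 \le \beta_i < \pi/2$ for $i=1,2$, and that
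$\beta_1 + \beta_2 - \beta_0 = \pi/2$. Then
\begin{equation}\label{3c}
{\cal V}(x,\beta_1) + {\cal V}(x,\beta_2) - {\cal V}(x,\beta_0) < 3c .
\end{equation}
\end{proposition}

\pf
Let $x$ have coordinates $(u,s)$, and prolong $Ox$ to meet $FV$ at $e(s_1)$. Then $G(s_1) - {\cal V}(x,\beta_x)$ is the
integral of $W$ over the points $(t,s')$ with $u \le t \le h_0$ and $0 \le s' \le s(t)$, where $(t,s(t))$ is on the ray.
By (\ref{trig}), $\sn s(t) \le \tn t/\sqrt{3}$. Since $\psi_u \ge 0$, at these points $W \ge U(e(s'))$.
Hence (\ref{Ub}) implies
$$
{\cal V}(x,\beta_x) \le c + \tfrac23 \omega J .
$$
The LHS of (\ref{3c}) exceeds ${\cal V}(x,\beta_x)$ by at most the sum of the integrals of $D$ over
$[\beta_x,\beta_2]$ and $[\beta_0,\beta_1]$. The lengths of these intervals add to $2 \tau := \pi/2 - \beta_x$,
where $\pi/6 \le \tau \le \pi/4$. As $D$ is decreasing, the sum is at most
$$
2 \int_{\beta_x}^{\beta_x + \tau} D \, d\beta
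= 2 \tau A_0 - 1.66 \, \tau \omega J - \omega \tn^2 u \, ( \tau - \tfrac12 \sin 2 \tau ).
$$
Write $2 \tau A_0 = 0.6 A_0 + (2 \tau - 0.6) A_0$, and in the second term use
$A_0 \le \omega (\tn^2 u + 2J)/6$. The LHS of (\ref{3c}) is then bounded by
$$
c + 0.6 A_0 - \omega J \Big ( \big (1.66 - \tfrac23 \big ) \tau - \tfrac{7}{15} \Big )
- \omega \tn^2 u \Big ( \tfrac23 \tau + \tfrac{1}{10} - \tfrac12 \sin 2 \tau \Big ).
$$
Both large brackets increase on $[\pi/6,\pi/4]$. At $\tau = \pi/6$ they exceed $0.05$ and $0.01$ respectively.
Finally, $0.6 A_0 < 2c$ by Proposition \ref{Gp}.
\epf

\subsection{Bases far from the apex}
For $h_0 \le r \le R$ let $\vartheta(r)$ be the polar angle of the point of $FV$ at distance $r$ from $O$.
We extend this definition by $\vartheta(r) = 0$ for $r \le h_0$, and $\vartheta(r) = \alpha$ for $r \ge R$.

\begin{proposition}\label{far}
Consider a triangle $p x_1 x_2$ with apex $p$. Suppose that $r_i := |p x_i| \le R$, and that the line $x_1 x_2$ is at
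distance $h \ge h_0$ from $p$. There is a Lipschitz function $\phi$ on the triangle which vanishes within
distance $\varrho$ of $p$, equals $\psi(t,\vartheta(r_i))$ at distance $t$ from $p$ along $p x_i$, and has cost at most $2c$.
The cost is less than $2c$ unless the triangle consists of two copies of $\Delta$ joined along $OF$.
\end{proposition}

\pf
Let $\Theta$ be the angle at $p$, let $\vartheta_i = \vartheta(r_i)$, and let $e(s_i)$ be the point of $FV$ with polar angle
$\vartheta_i$. By (\ref{trig}), at a given distance $r$ from the apex the angle $\beta$ is no larger on the line $x_1x_2$ than on $FV$.
So along the base the polar angle, measured from the perpendicular, is at most $\vartheta(r)$ in absolute value.
Moreover (\ref{dh}) gives $|d \vartheta(r)/d\theta| \le 1$. Hence
$|\vartheta_1 - \vartheta_2| \le \Theta \le \vartheta_1 + \vartheta_2$, and there is a point $e(s_0)$ with
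$s_0 \le \min (s_1,s_2)$ whose polar angle is $(\vartheta_1 + \vartheta_2 - \Theta)/2$.

For $i=1,2$ place a copy of the triangle $O e(s_0) e(s_i)$, carrying the function $\psi$, inside the angle at $p$
with $O e(s_i)$ along $p x_i$. The two copies meet along a common side $pq$, on which the functions agree.
By the comparison of the angles $\beta$, they lie inside $p x_1 x_2$. Their combined cost is
$G(s_1) + G(s_2) - 2 G(s_0)$. What remains is the triangle $x_1 q x_2$. If this is degenerate, the assertions
follow from the strict monotonicity of $G$.

Otherwise the remaining triangle has angle $\pi - 2 \beta(s_0)$ at $q$, with $s_0 > 0$, and certain angles $\epsilon_i$ at $x_i$.
On it define
$$
\phi(z) = \psi(e(s(z))), \qquad s(z) := \max_{i=1,2} \, ( s_i - |z x_i| ).
$$
We have $s(z) \ge s_0$. Indeed, if not, all three of $x_1,x_2,q$ would be closer to $q$ than to $z$, and by convexity
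so would $z$ itself. On the side $x_i q$ the maximum is given by the $i$th term, so $\phi$ is continuous there.
Suppose the maximum at $z$ is given by the $i$th term. As the angle $p x_i z$ is at least the angle $p x_i q$, we have
$|pz| \ge |O e(s(z))|$. Thus $\phi$ vanishes on the trap.

The set on which the $i$th term is the larger is star-shaped about $x_i$. Describe it in polar coordinates about $x_i$ by
$\sigma \le d_i(\nu)$, $0 \le \nu \le \epsilon_i$. On this set the integrand in (\ref{cost}) is $W(e(s_i - \sigma))$.
By (\ref{A}), for $d = d_i(\nu)$,
$$
\int_0^d W(e(s_i - \sigma)) \sn \sigma \, d\sigma
= \big ( a \cs d - y \sn d \big ) \big |_{s = s_i - d} - a(s_i) \le a(s_0) \cs d .
$$
Using $\cs = 1 - KC$ and the Gauss--Bonnet formula, the integral over $x_1 q x_2$ is therefore at most
$$
a(s_0) \big ( \epsilon_1 + \epsilon_2 - K \, {\rm area} (x_1 q x_2) \big ) = 2 \beta(s_0) a(s_0) < 2 G(s_0).
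$$
The total cost is less than $G(s_1) + G(s_2) \le 2c$.
\epf

Parts of a base at distance $r \ge R$ from the apex will be called \emph{outer}. Over an outer part we always take
the radial function $\phi = \psi(\min (t,R),\alpha)$, where $t$ is the distance from the apex. Its cost per unit angle is
\begin{equation}\label{out}
\Gamma(V) + U(V) (C(r) - C(R)) \le 0 ,
\end{equation}
with strict inequality for $r > R$. To see this, recall that $\Gamma(V) = 0$. Also $U(V) < 0$, because on $FV$ the function
$U$ is nonconstant, is least at $V$, and by (\ref{W}) has nonpositive mean.

\section{The largest eigenvalue}
\subsection{Closed surfaces}
We call a configuration $p_1,\dots,p_N$ \emph{regular} if $m$ is an integer and its lift to the universal cover is the vertex set of a
tessellation by equilateral triangles, with $m$ meeting at each vertex. Equivalently, the Voronoi cells of the lift are regular
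$m$-gons with angles $2\pi/3$, each made of $2m$ copies of $\Delta$.

\begin{proposition}\label{main}
For every $0 < \varrho < R$ and all distinct $p_1,\dots,p_N \in S$ we have
$$
\lambda(p_1,\dots,p_N) \le \Lambda .
$$
Equality holds if and only if the configuration is regular.
\end{proposition}

\pf
For a regular configuration, reflection of $\psi$ gives a trial function with Rayleigh quotient $\Lambda$.
Any other trial function has quotient at least $\Lambda$ on each copy of $\Delta$. Hence $\lambda = \Lambda$.
For a configuration which is not regular we will construct a Lipschitz function $\phi$, vanishing on the traps, such that
\begin{equation}\label{neg}
\int_S \big ( |\nabla \phi|^2 - \Lambda \phi^2 \big ) < 0 .
\end{equation}
Such a function is necessarily nonzero, so this suffices.

Form the Voronoi tessellation of the lifted configuration. Its cells are compact convex polygons, and all that follows
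is done equivariantly, with edges and vertices counted on $S$. The centres nearest to a vertex lie on a circle about it.
If there are more than three, triangulate their convex hull by diagonals. The vertex is then regarded as several vertices,
one for each triangle, joined by edges of length zero, one for each diagonal. Now every vertex has degree three, and by
Euler's formula the number of vertices is $2(N - \chi) = mN/3$.

Each edge is the base of two triangles, mirror images of each other, whose apexes are the adjacent centres.
These triangles tile $S$. We define $\phi$ on one triangle of each pair and reflect it to the other, and we refer to the
cost of one of them as the cost of the edge. Let $h$ be half the distance between the two centres.

For a vertex $x$ let $r_x$ be its distance to its three centres. These divide the circle into three arcs, one for each edge
ending at $x$. Write the angles of the arcs as $\pi - 2 \beta^{(i)}$. Then
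\begin{equation}\label{sum}
|\beta^{(i)}| < \pi/2, \qquad \beta^{(1)} + \beta^{(2)} + \beta^{(3)} = \pi/2, \qquad \sn h^{(i)} = \sn r_x \cos \beta^{(i)} .
\end{equation}
The triangle over the $i$th edge has angle $\pi/2 - \beta^{(i)}$ at $x$. At most one of the $\beta^{(i)}$ at a vertex is
nonpositive. The values at the two ends of an edge have nonnegative sum, and a negative value means that the foot of the
perpendicular from the apex lies beyond that end.

An edge which is not entirely outer is called \emph{near} if $h < h_0$, and \emph{far} if $h \ge h_0$.
A vertex is called \emph{dependent} if a near edge ends there with a negative angle $-\beta_0$.
In this case $r_x < R$. By (\ref{sum}) the other two angles at the vertex exceed $\beta_0$, so the other two edges are
near and have strictly smaller $h$.

We give each vertex $x$ a label $\vartheta_x \in [0,\alpha]$, and arrange that
\begin{equation}\label{col}
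\phi = \psi(\min(t,R), \vartheta_x)
\end{equation}
at distance $t$ along each segment from an adjacent centre to $x$. This ensures that the pieces fit together continuously.
If $x$ is not dependent, we set $\vartheta_x = \vartheta(r_x)$. The labels of dependent vertices are specified below.
Let $\hat{x}$ be the point with polar coordinates $(\min(r_x,R),\vartheta_x)$. For a vertex which is not dependent,
$\hat{x}$ lies on $OF$ or $FV$.

Over all outer parts we use the radial function of (\ref{out}). Over the rest of a far edge we use
Proposition \ref{far}. Neither end of a far edge is dependent, so this agrees with (\ref{col}), and the edge costs at most $2c$.

The near edges are treated in order of decreasing $h$. Consider an end $x$ of such an edge at which the angle
$\beta$ is nonnegative. Its label is already known. If $r_x > R$, first replace $x$ by the point at which the outer part stops,
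and $\beta$ by the angle there. We have $\beta \ge \beta_{\hat{x}}$. For a vertex which is not dependent this follows from $h < h_0$,
and for a dependent vertex it is verified in the next paragraph. The right triangle formed by the apex, $x$ and the foot of the
perpendicular is congruent to the triangle defining ${\cal V}(\hat{x},\beta)$, and we transfer $\psi$ to it by this congruence.
If both ends have nonnegative angles, the two functions so obtained equal $\psi(t,0)$ on the perpendicular, and together they define $\phi$.
The cost of the edge is then at most the sum of the two values of ${\cal V}$.

Suppose instead that the other end $x'$ has the negative angle $-\beta_0$, so that it is dependent.
The triangle over the edge, less any outer part, is contained in the right triangle belonging to $x$, and we define $\phi$ by restriction.
We take $\vartheta_{x'}$ to be the polar angle of the image of $x'$ under the congruence, or zero if this angle is negative.
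Then (\ref{col}) holds at $x'$, and $\hat{x}' \in \Delta$. Since the image of the foot has nonpositive polar angle,
$\beta_0 \ge \beta_{\hat{x}'}$. The other two angles at $x'$ are larger still, as was required above.
The discarded part of the right triangle has cost ${\cal V}(\hat{x}',\beta_0)$, so the edge costs at most
$$
{\cal V}(\hat{x},\beta) - {\cal V}(\hat{x}',\beta_0).
$$

In every case the two ends of an edge of length zero receive the same label. Thus $\phi$ is well defined and Lipschitz.
It vanishes within distance $\varrho$ of the nearest centre, and hence on all the traps.

Now distribute the bounds for the costs among the vertices. Each end of a far edge receives $c$, and each end of an entirely
outer edge receives $0$. Each end of a near edge receives its term $\pm {\cal V}$. A vertex which is not dependent then receives at most
$3c$, by Proposition \ref{one}. A dependent vertex receives less than $3c$, by Proposition \ref{three}.
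The angles at each centre add to $2 \pi$. Summing (\ref{cost}) over all triangles, and using (\ref{c}), gives
$$
\int_S \big ( |\nabla \phi|^2 - \Lambda \phi^2 \big ) + b |S| + 2 \pi N H_0
\le 2 \cdot \frac{mN}{3} \cdot 3c = b |S| + 2 \pi N H_0 .
$$

Suppose that equality holds. Then there are no dependent vertices, and as $c > 0$ there are no entirely outer edges.
There are no near edges either, because the case of equality in Proposition \ref{one} has $h = h_0$.
By (\ref{out}) and Proposition \ref{far}, every triangle consists of two copies of $\Delta$ joined along $OF$.
The configuration is therefore regular. In all other cases we have (\ref{neg}).
\epf

For example, the 24 vertices of the regular triangulation of the Klein quartic ($m=7$) give the largest eigenvalue possible
for 24 traps on any hyperbolic surface of genus three. The same is true in genus two for the 6 vertices of the regular
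triangulation of the Bolza surface ($m=8$). If $S$ carries no regular configuration of $N$ points the bound is strict, and our argument
does not identify the maximizer. We remark too that the finiteness of $\lambda$ for all $\varrho < R$ is the classical bound on the
density of a covering by equal discs \cite{Ke39,FT64}.

\subsection{The plane and bounded domains}
For the remainder let $K = 0$, and write $\Lambda(\varrho)$ for the value of $\Lambda$ at unit density $N = |S|$.
The range of the radius is then $0 < \varrho < (4/27)^{1/4}$, and by scaling the value at density $n$ is
$n \Lambda(\varrho \sqrt{n})$. The function $\Lambda(\varrho)$ is increasing and continuous. Continuity from the right follows
by using $(\psi - \epsilon)_+$ as a trial function, and continuity from the left by taking a limit of normalized eigenfunctions.

\begin{proposition}\label{plane}
Let traps of radius $\varrho$ be centred at a locally finite subset of the plane. Suppose that there are squares $Q_k$, of
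side $\ell_k \to \infty$, containing at most $(1 + o(1)) \ell_k^2$ centres. Then the bottom of the spectrum of the Dirichlet
Laplacian outside the traps is at most $\Lambda(\varrho)$. For the triangular lattice of unit density it is equal to $\Lambda(\varrho)$.
\end{proposition}

\pf
Keep the centres lying in $Q_k$, and add $O(\ell_k)$ traps covering the points of $Q_k$ within distance $\varrho$ of its boundary.
After adding further traps if necessary, the density $n_k$ of centres in $Q_k$ tends to one. Identify opposite sides of $Q_k$.
Proposition \ref{main} supplies a function on the torus with Rayleigh quotient at most $n_k \Lambda(\varrho \sqrt{n_k})$.
This function vanishes near the boundary of $Q_k$, and its extension by zero vanishes on all the original traps.
Letting $k \to \infty$ gives the bound. For the triangular lattice the reverse inequality holds on each copy of $\Delta$.
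\epf

The same trial functions determine the leading large $N$ form of the optimal eigenvalue in a domain.

\begin{proposition}
Let $\Omega \subset \mathbb R^2$ be a bounded domain whose boundary has measure zero. Let $\lambda_N^*$ be the supremum of
the first Dirichlet eigenvalue of $\Omega$ with $N$ closed discs of radius $\varrho (|\Omega|/N)^{1/2}$ removed,
taken over all positions of the discs. For $0 < \varrho < (4/27)^{1/4}$ we have
$$
\lim_{N \to \infty} \frac{|\Omega|}{N} \lambda_N^* = \Lambda(\varrho).
$$
\end{proposition}

\pf
Dilate $\Omega$ to have area $N$, so that the discs have radius $\varrho$. The squares of a grid of side $N^{1/4}$ which
lie inside the dilated domain have total area $(1 - o(1))N$. Whatever the positions of the discs, one of these squares
contains at most $(1 + o(1)) N^{1/2}$ centres. The trial function of the previous proof, supported in this square,
shows that the upper limit is at most $\Lambda(\varrho)$.

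In the other direction, take a triangular lattice of density $n < 1$. For large $N$ at most $N$ of its discs meet the dilated domain.
Removing these gives an eigenvalue at least $n \Lambda(\varrho \sqrt{n})$, by domain monotonicity and Proposition \ref{plane}.
The result follows on letting $n \to 1$.
\epf

\end{document}
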